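\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title[Wild solutions singular at a single point]{Wild solutions of the Navier-Stokes equations whose singular set in space is a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}

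\begin{document}

\begin{abstract}
We construct finite energy weak solutions of the unforced three dimensional Navier-Stokes equations which start from rest, do not remain at rest, and are smooth away from one fixed point in space. They are self-similar, axisymmetric without swirl, and continuous in time with values in $L^p$ for every $p<3$. The proof uses neither convex integration nor an instability.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the \emph{incompressible Navier-Stokes equations} on $\R^3$, with no external force:
\begin{equation}\label{eq:NS}
\partial_t v+\div(v\otimes v)+\nabla p-\Delta v=0,\qquad \div v=0,\qquad v|_{t=0}=v_0 .
\end{equation}
Our notion of solution is the whole space version of the one used by Buckmaster, Colombo and Vicol~\cite{BCV}.

\begin{definition}[\bf Weak solution]\label{def:weak}
A divergence-free field $v\in C^0([0,\infty);L^2(\R^3))$ is a \emph{weak solution} of \eqref{eq:NS} if
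\[
\int_{\R^3}v_0\cdot\varphi(\cdot,0)\,dx+\int_0^\infty\!\!\int_{\R^3}v\cdot\big(\partial_t\varphi+(v\cdot\nabla)\varphi+\Delta\varphi\big)\,dx\,dt=0
\]
for all divergence-free $\varphi\in C_c^\infty(\R^3\times[0,\infty))$. Its \emph{singular set} consists of the points of $\R^3\times[0,\infty)$ which have no neighborhood on which $v$ is bounded.
\end{definition}

Such solutions are not determined by their initial datum~\cite{BV}, and by~\cite{BCV} uniqueness fails even if the singularities are confined to a set of times of dimension less than $1$. It is natural to ask how much of \emph{space} must be singular for uniqueness to fail. Our main result is that one point is enough.

\begin{theorem}[\bf Main result]\label{thm:main}
For every $E>0$ there exists a weak solution $v$ of \eqref{eq:NS} with
\[
v_0=0\qquad\text{and}\qquad \norm{v(t)}_{L^2}^2=E\sqrt t\quad\text{for all }t\ge0,
\]
which has the following properties.
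\begin{enumerate}
\item[(i)] $v\in C^\infty\big((\R^3\setminus\{0\})\times(0,\infty)\big)$, and the singular set of $v$ is $\{0\}\times[0,\infty)$.
\item[(ii)] $v\in C^0([0,\infty);L^p\cap H^s\cap W^{1,q})$ for all $1\le p<3$, $0\le s<1/2$ and $1<q<3/2$. For every $k\ge0$ and $\eps>0$,
\[
|\nabla^kv(x,t)|\le \frac{C_{k,\eps}}{|x|^{1+k}}\Big(\frac{\sqrt t}{|x|}\Big)^{\eps}\quad\text{if }|x|\le\sqrt t,
\qquad
|v(x,t)|\le \frac{C\,t^{3/2}}{|x|^{4}}\quad\text{if }|x|\ge\sqrt t .
\]
\item[(iii)] $v$ is self-similar, axisymmetric without swirl, and symmetric under reflection in the plane $\{x_3=0\}$. Its azimuthal vorticity is nonnegative in $\{x_3>0\}$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:outline} reduces Theorem~\ref{thm:main} to three propositions, which are proved in Sections~\ref{sec:profiles}--\ref{sec:virial}.

\begin{remark}[\bf Sharpness of the regularity]
The zero solution has the same datum as $v$. Weak solutions are unique in $C^0_tL^3_x$~\cite{FLT,LM}, and both $H^{1/2}$ and $W^{1,3/2}$ embed in $L^3$. Hence none of the upper endpoints $p=3$, $s=1/2$, $q=3/2$ can be included in (ii). Note also that the non-uniqueness takes place in a symmetry class in which smooth solutions exist globally~\cite{La,UY}.
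\end{remark}

\begin{remark}[\bf Size of the singular set]
The singular set of $v$ has Hausdorff dimension $1$ in the four dimensional space-time. This is borderline for the theorem of Caffarelli, Kohn and Nirenberg~\cite{CKN}, by which a suitable weak solution cannot be singular along a curve. The singularity may also be switched off. From any time $T>0$ we may continue $v$ by a Leray-Hopf solution which is axisymmetric without swirl, and hence smooth for $t>T$. Since $E$ is arbitrary, any amount of energy can be created at one point in an arbitrarily short time.
\end{remark}

\begin{remark}[\bf What is not proved]
Theorem~\ref{thm:main} concerns the datum $v_0=0$, whereas the result of~\cite{BCV} applies to every strong datum on the torus. Our singular times fill an interval, and the energy inequality fails. We do not settle the question, raised in~\cite{BCV}, of wild solutions whose singular times have zero $1/2$-dimensional measure.
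\end{remark}

\subsection{Background}
Finite energy non-uniqueness from smooth data has so far been obtained by convex integration. This begins with~\cite{BV,BCV}, and was carried to $\R^3$ in~\cite{MNY}. In the class $C^0_tL^2_x$, a recent result of Nguyen and Wang~\cite{NW} reaches $C^0_tW^{1,q}_x$ with $q$ slightly larger than $6/5$, for a dense set of data. Zhao~\cite{Zh} constructs compactly supported stationary solutions in $L^2$. Without the requirement of bounded energy, Cheskidov and Luo~\cite{CL} make the dimension of the singular times arbitrarily small, and Cheskidov, Dai and Palasek~\cite{CDP}, building on~\cite{CP}, reduce them to a single instant. In all of these works the perturbations are spread over open subsets of space.

A second approach, due to Jia and \v Sver\'ak~\cite{JS}, starts from an unstable self-similar solution. It has produced non-unique Leray-Hopf solutions with a force~\cite{ABC}, and more recently without one~\cite{HWY,HQSZ}, including in the axisymmetric swirl-free class~\cite{CIJP}. By weak-strong uniqueness, the unforced branching in these works requires a singular datum. The solutions of Theorem~\ref{thm:main} are also self-similar, but their datum vanishes and it is the profile which is singular. Self-similar solutions with zero datum were found for semilinear heat equations by Haraux and Weissler~\cite{HW}.

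\subsection{Point singularities and jets}
The classical point singularity of a viscous flow is Landau's jet~\cite{Lan}. It is driven by a point force, and so it is not a weak solution of the unforced equation. \v Sver\'ak~\cite{Sv} proved that there are no other steady $(-1)$-homogeneous solutions which are smooth off the origin. Miura and Tsai~\cite{MT} showed that small steady point singularities are asymptotic to Landau jets, and steady singularities of size $o(1/|x|)$ are removable~\cite{KK}.

The picture behind Theorem~\ref{thm:main} is a pair of opposite jets, whose forces cancel. Each jet draws fluid inwards along the plane of symmetry, and thereby loses momentum to the other. Schneider~\cite{Sch} found by formal asymptotics that the momentum flux of a laminar jet issuing from a wall decays logarithmically for this reason. This suggests that two jets whose strength diverges slowly at the origin can persist with no force at all. We do not use this asymptotic description. Instead we prove an a priori estimate which says that the momentum flux cannot decay like any power of the distance.

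\section{Outline of the proof}\label{sec:outline}

\subsection{The profile equation}
Let $a\in(0,1)$ be the absolute constant fixed after Lemma~\ref{lem:poincare}. We look for
\begin{equation}\label{eq:ansatz}
v(x,t)=(2at)^{-1/2}\,U\big(x/\sqrt{2at}\big),
\end{equation}
where
\begin{equation}\label{eq:profile}
-\Delta U+W\cdot\nabla U-aU+\nabla P=0,\qquad \div U=0,\qquad W:=U-ax .
\end{equation}

We use cylindrical coordinates $(r,\theta,z)$, and write $\R^3_+=\{z>0\}$ and $B_R^+=B_R\cap\R^3_+$. Integrals are over subsets of $\R^3_+$ unless stated otherwise. A function of $(r,z)$ is also regarded as a function of $X=(X_h,z)\in\R^4\times\R$ with $r=|X_h|$. Then $dX=\pi r^2dx$, and the five dimensional Laplacian is $\Delta_5=\Delta+\frac2r\partial_r$. We fix a smooth nonincreasing cutoff $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Given a bounded, compactly supported function $\Omega(r,z)$ on $\R^3_+$, let
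\begin{equation}\label{eq:green}
\Phi(X)=\int_{\R^5_+}G(X,X')\Omega(X')\,dX',\qquad G=c_5\,(d^{-3}-d_+^{-3}),
\end{equation}
where $c_5=1/(8\pi^2)$, $d=|X-X'|$ and $d_+^2=d^2+4zz'$. Thus $-\Delta_5\Phi=\Omega$, and $\Phi=0$ on $\{z=0\}$. Define $\psi=r^2\Phi$ and $U=U_re_r+U_ze_z$ by
\begin{equation}\label{eq:BS}
U_r=-\frac{\partial_z\psi}{r}=-r\partial_z\Phi,\qquad U_z=\frac{\partial_r\psi}{r}=2\Phi+r\partial_r\Phi .
\end{equation}
Then $\div U=0$ and $\curl U=r\Omega\, e_\theta$. We extend $U_r$ evenly, and $U_z,\Omega$ oddly, to $z<0$. The curl of \eqref{eq:profile} is the scalar equation
\begin{equation}\label{eq:vort}
\LL\Omega:=-\Delta_5\Omega+W\cdot\nabla\Omega-3a\Omega=-\Delta\Omega-\tfrac2r\partial_r\Omega+\div(W\Omega)=0 .
\end{equation}
We work with $\Omega\ge0$ in $\R^3_+$. This class of anti-parallel flows has been studied for the Euler equations, see~\cite{CJ}.

\subsection{Approximate profiles and the main proposition}
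We drive the flow by a tangential stress on a disc of radius $\rho$ in the plane of symmetry, and then let $\rho\to0$. Fix a smooth even function $g$ with $g(0)=1$, $g'<0$ on $(0,1)$, and $g=0$ on $[1,\infty)$.

\begin{definition}[\bf Approximate profile]
Let $0<\rho\le1/100$ and $D=B_{1/\rho}^+$. An \emph{approximate profile} is a function $\Omega(r,z)\geq0$, vanishing outside $\overline D$, which for some $\lambda\ge0$ is a classical solution of
\begin{equation}\label{eq:approx}
\LL\Omega=0\ \text{ in }D,\qquad \Omega=\lambda g(r/\rho)\ \text{ on }\{z=0\},\qquad\Omega=0\ \text{ on }\{|x|=1/\rho\},
\end{equation}
with $U$ given by \eqref{eq:green}--\eqref{eq:BS}.
\end{definition}

By elliptic regularity $\Omega$ and $U$ are smooth in $\overline D\setminus\{|x|=1/\rho\}$, and \eqref{eq:profile} holds in $D$ for some $P$. The reflected fields solve \eqref{eq:profile} in $\{\rho<|x|<1/\rho\}$. We measure the flow at scale $R$ by
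\[
U_R=RU(R\,\cdot),\qquad\Omega_R=R^3\Omega(R\,\cdot),\qquad F(R)=1+\frac1R\int_{B_{4R}^+}|U|^2dx=1+\int_{B_4^+}|U_R|^2dx .
\]
Fix $N>0$. The implicit constants in $\les$ may depend on $N$ and on fixed exponents, but never on $\rho$, $\lambda$ or $R$. We assume that $\rho$ is small in terms of $N$.

\begin{proposition}\label{prop:profiles}
For each $\rho$ there is an approximate profile with $\norm{U}_{L^2(\R^3_+)}=N$. Every such profile satisfies
\begin{align}
|\nabla^kU(x)|&\les |x|^{-1-k}F(|x|)^{C_k} &&\text{for }8\rho\le|x|\le1,\label{eq:inner}\\
|\Omega(x)|&\les|x|^{-10},\quad |U(x)|\les|x|^{-4}&&\text{for }|x|\ge1.\label{eq:outer}
\end{align}
Moreover, $U$ is bounded in $C^k(K)$ as $\rho\to0$, for every $k$ and every compact $K\subset\R^3\setminus\{0\}$.
\end{proposition}

The danger is that all of the energy concentrates at the origin as $\rho\to0$. The next estimate excludes this.

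\begin{proposition}[Main estimate]\label{prop:main}
Let $0<\sigma<1$. Every approximate profile with $\norm{U}_{L^2(\R^3_+)}=N$ satisfies
\[
I:=1+\int|x|^{-\sigma}|U|^2\,dx\le C(N,\sigma).
\]
\end{proposition}

For fixed $\rho$ the quantity $I$ is finite. We prove Proposition~\ref{prop:main} in two stages, which bound $I$ by a sublinear function of itself.

\subsection{Bernoulli stage}
Consider the Bernoulli function
\begin{equation}\label{eq:H}
H=P+\tfrac12|U|^2-a\,x\cdot U,
\end{equation}
normalized to vanish at $(r,z)=(0,1)$. It is quadratic in $U$, so one expects it to be of size $I$. Away from the axis its positive part is much smaller.

\begin{proposition}\label{prop:bernoulli}
In the setting of Proposition~\ref{prop:main}, there is $c=c(\sigma)\in(0,1/2)$ such that for every $\delta\in(0,1)$,
\[
J_\delta:=\int_{B_1^+\cap\{r\ge\delta|x|\}}|x|^{-\sigma}H_+\,dx\le C_\delta\, I^{1-c}.
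\]
\end{proposition}

The proof, in Section~\ref{sec:bernoulli}, rests on a pointwise bound for $H$ in terms of $\Omega$. We obtain it from an axisymmetric version of an observation of Amick~\cite{Am} on plane steady flows: the Bernoulli function, corrected by a multiple of the stream function, is monotone along the level curves of the vorticity.

\subsection{Virial stage}
The energy away from the axis is measured by
\[
\Theta:=\int\frac{r^2}{|x|^2}\,|x|^{-\sigma}|U|^2\,dx .
\]

\begin{proposition}\label{prop:virial}
In the setting of Proposition~\ref{prop:main}, for every $\delta\in(0,1)$ there is $\delta'\in(0,\delta)$ such that
\begin{align}
\Theta&\les \delta I+J_{\delta'}+C_\delta I^{1/2},\label{eq:virial1}\\
I&\les 1+\Theta .\label{eq:virial2}
\end{align}
The implicit constants do not depend on $\delta$.
\end{proposition}

Both bounds come from testing \eqref{eq:profile} with homogeneous vector fields, in the spirit of the weighted estimates of Frehse and R\r u\v zi\v cka~\cite{FR}. The second expresses that a jet can lose momentum only through the flow away from the axis.

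\begin{proof}[Proof of Proposition~\ref{prop:main}]
Propositions~\ref{prop:bernoulli} and~\ref{prop:virial} give $I\le C\delta I+C_\delta I^{1-c}$. Choose $\delta$ with $C\delta\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose $N$ with $2\sqrt{2a}\,N^2=E$, and let $\rho\to0$. By Proposition~\ref{prop:profiles}, a subsequence of the approximate velocities converges in $C^\infty_{\rm loc}(\R^3\setminus\{0\})$ to a field $U$. The limit has the symmetries in (iii), obeys \eqref{eq:outer}, and solves \eqref{eq:profile} away from the origin. By Proposition~\ref{prop:main} and \eqref{eq:outer} the convergence is strong in $L^2(\R^3)$. Hence $\norm{U}_{L^2(\R^3)}^2=2N^2$, and $\div U=0$ on all of $\R^3$. Proposition~\ref{prop:main} also gives $F(R)\les R^{\sigma-1}$ for $R\le1$ and every $\sigma<1$. Thus \eqref{eq:inner} yields
\begin{equation}\label{eq:pointwise}
|\nabla^kU(x)|\le C_{k,\eps}|x|^{-1-k-\eps}\qquad\text{for }0<|x|\le1 .
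\end{equation}

We check that no force remains at the origin. For divergence-free $\varphi\in C_c^\infty(\R^3)$ let
\[
\Lambda(\varphi)=\int_{\R^3}U\otimes U:\nabla\varphi+U\cdot(\Delta\varphi-ax\cdot\nabla\varphi-2a\varphi)\,dx .
\]
This vanishes if $\varphi=0$ near the origin. Since $U(-x)=-U(x)$, it also vanishes if $\varphi$ is even. If $\varphi$ is odd, then $\varphi=\curl A$ with $A$ smooth and $A=O(|x|^2)$. The field $\varphi_s=\curl(\zeta(|x|/s)A)$ agrees with $\varphi$ near $0$, so
\[
|\Lambda(\varphi)|=|\Lambda(\varphi_s)|\le C\int_{B_{2s}}\big(|U|^2+s^{-1}|U|\big)dx\longrightarrow0\qquad\text{as }s\to0 .
\]
Therefore $\Lambda=0$, and the field $v$ in \eqref{eq:ansatz} solves \eqref{eq:NS} in the weak sense for $t>0$. As $\norm{v(t)}_{L^2}^2=E\sqrt t$, it is a weak solution with datum $0$.

By \eqref{eq:outer} and \eqref{eq:pointwise}, we have $U\in L^p$ for $1\le p<3$ and $\curl U\in L^q$ for $q<3/2$. The Calder\'on-Zygmund and Sobolev inequalities give $U\in W^{1,q}\cap H^s$ in the stated ranges. These spaces are supercritical, so the corresponding norms of $v(t)$ tend to $0$ as $t\to0$. This proves (ii) and (iii).

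It remains to show that $U$ is unbounded near $0$. Otherwise $U$ is smooth on $\R^3$, by interior regularity for bounded weak solutions. We may then integrate \eqref{eq:vort} over $\R^3_+$, using large cutoffs and \eqref{eq:outer}, to find
\[
\int_{\{z=0\}}\partial_z\Omega\,dS+4\pi\int_0^\infty\Omega(0,z)\,dz=0 .
\]
Both integrands are nonnegative, so $\Omega(0,z)=0$. The strong maximum principle in $\R^5_+$ gives $\Omega\equiv0$. Then $U\equiv0$, which contradicts $N>0$. This proves (i).\qed

\section{Approximate profiles}\label{sec:profiles}

\subsection{Preliminary estimates}
The three lemmas in this subsection hold for every approximate profile, with constants independent of $N$.

\begin{lemma}\label{lem:mass}
For $R>0$, $\alpha>1/2$ and $0<\vartheta<2/3$,
\[
\int_{B_2^+}(r^2z)^\alpha\,\Omega_R\,dx\les F(R)^{1/2},\qquad \int_{B_2^+}\Omega_R^\vartheta\,dx\les F(R)^{\vartheta/2}.
\]
\end{lemma}

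\begin{proof}
By scaling let $R=1$. The function $\phi=(r^2z)^\alpha\zeta(|x|/2)$ vanishes on the axis and on the plane, and $|\nabla\phi|/r\in L^2$ because $\alpha>1/2$. Since $|\nabla\psi|=r|U|$, we have
\[
\int\Omega\phi\,dx=\int r^{-2}\,\nabla\psi\cdot\nabla\phi\,dx\les\norm{U}_{L^2(B_4^+)} .
\]
For the second bound choose $\alpha>1/2$ with $\alpha\vartheta<1-\vartheta$. Then $(r^2z)^{-\alpha\vartheta/(1-\vartheta)}$ is integrable on $B_2^+$, and H\"older's inequality applies.
\end{proof}

\begin{lemma}\label{lem:poincare}
There is an absolute constant $C_0\ge1$ such that for $0\le s\le2$,
\[
\int_{|x|>s}\Omega^2\,dx\le C_0\Big(\int_{|x|>s}|\nabla\Omega|^2dx+\norm{U}_{L^2(\R^3_+)}^2\Big).
\]
\end{lemma}

\begin{proof}
Hardy's inequality along rays handles the region $s<|x|\le4$. Cover the rest by cubes $Q$ of the unit lattice which lie in $\{|x|>2\}$. Let $\phi_Q$ be a translate of a fixed bump function of integral one, supported in the middle half of $Q$. There $r\ge1/4$, so
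\[
\Big|\int\Omega\phi_Q\,dx\Big|=\Big|\int U\cdot\curl(r^{-1}\phi_Qe_\theta)\,dx\Big|\les\norm{U}_{L^2(Q)} .
\]
Apply the Poincar\'e inequality in each cube and sum.
\end{proof}

The proof did not use the equation, so $C_0$ does not depend on $a$. We now fix $a=1/(100C_0)$.

Let $V=V_re_r+V_ze_z$ be a smooth axisymmetric field supported in $\overline{B_1}$, with $V_r$ even and $V_z$ odd in $z$. On the plane we have $U_z=0$ and $\partial_zU_r=r\Omega$. Testing \eqref{eq:profile} with $V$ in $\R^3_+$ therefore gives
\begin{equation}\label{eq:test}
\int\big(P\div V+U\otimes U:\nabla V\big)dx=\int_{\{z=0\}}r\Omega V_r\,dS-\int U\cdot(\Delta V-ax\cdot\nabla V-2aV)\,dx .
\end{equation}
Since $U$ and $P$ are smooth up to the plane, \eqref{eq:test} remains true if $V$ is smooth only away from $0$ and $|\nabla^jV|\les|x|^{1-\sigma-j}$ for $j\le2$, with $\sigma<1$. In that case the last integral is $O(I^{1/2})$, by the Cauchy-Schwarz inequality.

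\begin{lemma}\label{lem:source}
We have $\lambda\rho^3\les F(\rho)$.
\end{lemma}

\begin{proof}
Use \eqref{eq:test} with the divergence-free field $V=r^{-1}(-\partial_z\phi\,e_r+\partial_r\phi\, e_z)$, where $\phi=r^2z\,\zeta(|x|/\rho)$. On the disc $\{z=0,\ r\le\rho\}$ we have $V_r=-r$. Hence $\lambda\rho^4\les\int_{B_{2\rho}^+}(|U|^2+\rho^{-1}|U|)\,dx\les\rho F(\rho)$.
\end{proof}

\subsection{An estimate for the vorticity}
Let
\[
\DD(s)=\int_{|x|>s}|\nabla\Omega|^2dx+2\pi\int_s^\infty\Omega(0,z)^2dz .
\]
The exponent in the next lemma matters. It is, up to $\eta$, the one attained by a strong Landau jet.

\begin{lemma}\label{lem:dirichlet}
Let $\norm{U}_{L^2(\R^3_+)}=N$, $\rho\le R\le1$ and $\eta>0$. Then $\DD(2R)\les R^{-5}F(R)^{4+\eta}$.
\end{lemma}

\begin{proof}
Let $\rho<s\le2$, and let $S_s$ be the upper hemisphere of radius $s$. Multiply \eqref{eq:vort} by $\Omega$ and integrate over $\{|x|>s\}$. The term $-\frac2r\partial_r\Omega$ produces the axis integral in $\DD$ and a nonnegative term on $S_s$. The drift $-ax$ also contributes a term on $S_s$ with the good sign. Thus
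\[
\DD(s)\le\frac{3a}{2}\int_{|x|>s}\Omega^2dx+\int_{S_s}\big(\Omega|\nabla\Omega|+|U|\Omega^2\big)dS .
\]
We absorb the first term by Lemma~\ref{lem:poincare}, and rescale. With $y(s)=R^5\DD(Rs)$,
\[
y(s)\les1+\int_{S_s}\big(\Omega_R|\nabla\Omega_R|+|U_R|\Omega_R^2\big)dS\qquad\text{for }1<s<2 .
\]

Fix $\vartheta<2/3$ and write $F=F(R)$. By Lemma~\ref{lem:mass}, there is a set of $s\in(1,2)$ of measure at least $1/2$ on which
\[
\int_{S_s}|U_R|^2dS\les F,\qquad\int_{S_s}\Omega_R^\vartheta\,dS\les F^{\vartheta/2}.
\]
The function $\Omega_R$ vanishes on the equator of $S_s$, and $\int_{S_s}|\nabla\Omega_R|^2dS\le-y'(s)$. For $q=2,4$ the two dimensional Gagliardo-Nirenberg inequality gives
\[
\norm{\Omega_R}_{L^q(S_s)}\les(-y')^{\frac12(1-\frac\vartheta q)}\Big(\int_{S_s}\Omega_R^\vartheta\, dS\Big)^{1/q}.
\]
Hence on this set
\[
y\le C+CF^{\frac12+\frac\vartheta4}(-y')^{1-\frac\vartheta4}.
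\]
The function $y$ is nonincreasing. If $y(2)\ge2C$, it follows that $(y^{-\beta})'\gtrsim F^{-(1+\beta)(\frac12+\frac\vartheta4)}$ on the same set, where $1+\beta=(1-\vartheta/4)^{-1}$. Integrating, and using $(1+\beta)/\beta=4/\vartheta$, we obtain $y(2)\les F^{1+2/\vartheta}$. Now take $\vartheta$ close to $2/3$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:profiles}}
We begin with existence. Let $Y$ be the space of continuous axisymmetric functions on $\overline D$. Each element of $Y$ defines, through \eqref{eq:green}--\eqref{eq:BS}, a H\"older continuous drift $W$, and hence a linear operator $\LL$ on the five dimensional half-ball. Let $\nu$ be the principal Dirichlet eigenvalue of $\LL$, and $f>0$ the eigenfunction. It is axisymmetric, and by odd reflection it is $C^2$ up to the boundary. Integrating the last form of \eqref{eq:vort} with respect to $dx$ gives
\[
\nu\int_Df\,dx=-\int_{\partial D}\partial_nf\,dS+4\pi\int_0^{1/\rho}f(0,z)\,dz>0 .
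\]
Since $\nu>0$, the operator $\LL$ satisfies the maximum principle~\cite{BNV}. So the linear problem \eqref{eq:approx} with this drift has a unique solution, which is nonnegative.

This defines a continuous compact map $T:[0,\infty)\times Y\to Y$ with $T(0,\cdot)=0$, whose fixed points are approximate profiles. By the Leray-Schauder continuation theorem, in the form given in~\cite{Ra}, the connected component of $(0,0)$ in $\{(\lambda,\Omega):\Omega=T(\lambda,\Omega)\}$ is unbounded. It therefore suffices to show that $\norm{U}_{L^2(\R^3_+)}\le N$ implies $\lambda+\norm{\Omega}_{L^\infty}\le C$, where in this paragraph $C$ may depend on $\rho$ and $N$. Lemma~\ref{lem:source} bounds $\lambda$. The function $\Omega'=\Omega-\lambda g(r/\rho)\zeta(z/\rho)$ vanishes on $\partial D$, and $\norm{\LL\Omega'}_{L^2}\le C$. Testing with $\Omega'$, and using Lemma~\ref{lem:poincare} with $s=0$, we get
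\[
\norm{\nabla\Omega'}_{L^2}^2\le\tfrac{3a}2\norm{\Omega'}_{L^2}^2+C\norm{\Omega'}_{L^2},\qquad \norm{\Omega'}_{L^2}^2\le4C_0\norm{\nabla\Omega'}_{L^2}^2+C .
\]
Thus $\Omega$ is bounded in $H^1(D)\subset L^6(D)$, and $U$ is bounded in $L^\infty$. The global boundedness estimate for equations with bounded coefficients~\cite[Theorem 8.15]{GT}, applied in five dimensions, gives $\norm{\Omega}_{L^\infty}\le C$.

Now let $\norm{U}_{L^2(\R^3_+)}=N$ and $8\rho\le R\le1$. By Lemma~\ref{lem:dirichlet} at scale $R/4$, the $H^1$ norm of $\Omega_R$ on $\{1/2<|x|<2\}$ is bounded by a power of $F(R)$. Hence so is the $H^2$ norm of $U_R$ on a smaller annulus, and with it the $L^\infty$ norm. The field $U_R$ solves \eqref{eq:profile} with $aR^2$ in place of $a$. Each step of the usual interior bootstrap costs a fixed power of the previous bounds, which proves \eqref{eq:inner}. Since $\DD(1/4)\les1$, the same argument gives the uniform bounds on compact subsets of $\R^3\setminus\{0\}$.

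For $|x|\ge1$, the bound on $\DD(1/4)$ and Lemma~\ref{lem:poincare} give $\norm{U}_{H^2(B(x,1/4))}\les|x|$. Interpolating with the $L^2$ norm, we find $|U(x)|\les|x|^{3/4}$. Consequently
\[
\LL|x|^{-10}\ge\big(7a-C|x|^{-1/4}-70|x|^{-2}\big)|x|^{-10}>0\qquad\text{for }|x|\ge L_0=L_0(N).
\]
So $|x|^{10}\Omega$ has no positive interior maximum in $D\cap\{|x|>L_0\}$, and $\Omega\les|x|^{-10}$. Together with Lemma~\ref{lem:mass} this gives $\int z\,\Omega\,dX\les1$. For $|X'|\le|X|/2$ we have $G+|X||\nabla_XG|\les z'|X|^{-4}$. For large $|X|$, the region $|X'|\ge|X|/2$ contributes $O(|X|^{-8})$ to $\Phi+|X||\nabla\Phi|$. Hence $|U|\les|x|^{-4}$, and \eqref{eq:outer} is proved.\qed

\section{The Bernoulli function}\label{sec:bernoulli}

From now on $\Omega$ is an approximate profile with $\norm{U}_{L^2(\R^3_+)}=N$; in particular $\lambda>0$. In terms of \eqref{eq:H}, equation \eqref{eq:profile} reads $\nabla H=W\times\curl U-\curl\curl U$. Taking the divergence gives
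\begin{equation}\label{eq:Hsub}
-\Delta H+W\cdot\nabla H=-r^2\Omega^2\le0,
\end{equation}
so $H$ obeys the maximum principle, as in~\cite{NRS}. In the meridian plane the same equation is
\begin{equation}\label{eq:dH}
dH=-\Omega\,d(\psi+2z)+a\,r\Omega\,(z\,dr-r\,dz)+r\,(\partial_z\Omega\,dr-\partial_r\Omega\,dz).
\end{equation}
In particular
\begin{equation}\label{eq:Hbdry}
H(0,z)=2\int_z^1\Omega(0,z')\,dz',\qquad \partial_rH(r,0)=r\,\partial_z\Omega(r,0).
\end{equation}
By Proposition~\ref{prop:profiles}, the functions $H$, $U$, $\Omega$ and $\nabla\Omega$ are bounded on $\{1/2\le|x|\le1\}$.

\subsection{A pointwise bound}
Write $\widehat\Omega=\min(\Omega,\lambda)$.

\begin{lemma}\label{lem:amick}
For every $x\in B_1^+$ and every $z_0\in(0,1]$,
\[
H(x)\les z_0\,\widehat\Omega(x)+H(0,z_0)+z_0^{-1}.
\]
\end{lemma}

\begin{proof}
Define
\[
M(\kappa)=1+\kappa^{1/2}+\int_0^1\min(\Omega(0,z),\kappa)\,dz .
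\]
This function is increasing and concave, and $M(\kappa)\les z_0\kappa+H(0,z_0)+z_0^{-1}$ by \eqref{eq:Hbdry}. So it suffices to prove $H\les M(\widehat\Omega)$. Let $\mu(\kappa)$ be the volume of $\{x\in B_1^+:\Omega>\kappa\}$. By Lemma~\ref{lem:mass}, $\mu(\kappa)\les\kappa^{-1/2}$.

\emph{Step 1: a flux inequality.} Let $\OO$ be a union of components of $\{x\in B_1^+:\Omega>k\}$. For almost every $k>0$ we may integrate \eqref{eq:vort} over $\OO$. The diffusive flux through $\{\Omega=k\}$ has a sign, the terms on $\{|x|=1\}$ are bounded, and $\div(W\Omega)=\div(W(\Omega-k))-3ak$. Since $W$ is tangent to the plane, we obtain
\begin{equation}\label{eq:flux}
\int_{\partial\OO\cap\{z=0\}}\partial_z\Omega\,dS+4\pi\int_{\OO\cap\{r=0\}}(\Omega-k)\,dz\le3ak\,\mu(k)+C\les1+k^{1/2}.
\end{equation}

\emph{Step 2: the plane.} Let $0<r<\rho$ and $k=\lambda g(r/\rho)$, and take for $\OO$ the whole superlevel set. By \eqref{eq:Hbdry}, the first term in \eqref{eq:flux} is $2\pi(H(r,0)-H(0,0))$, and $H(0,0)=2\int_0^1\Omega(0,z)\,dz$. Therefore
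\begin{equation}\label{eq:plane}
H(r,0)\les M(\Omega(r,0))
\end{equation}
for almost every $r<\rho$, and by continuity for all $r\le\rho$. For $\rho\le r\le1$ we have $\partial_z\Omega(r,0)\ge0$, so $H(r,0)\le H(1,0)$, and \eqref{eq:plane} holds there as well. The maximum principle now gives
\begin{equation}\label{eq:top}
H\les M(\lambda)\qquad\text{in }B_1^+ .
\end{equation}

\emph{Step 3: a level curve.} Let $\kappa_0=1+\max_{|x|=1}\Omega\les1$, and suppose that $\kappa_0\le\kappa<\lambda/2$. By Sard's theorem and the coarea formula, there is a regular value $k\in(\kappa,2\kappa)$ for which \eqref{eq:flux} holds and
\begin{equation}\label{eq:coarea}
\int_{\{\Omega=k\}}\frac{r\,d\ell}{|\nabla\Omega|}\les\frac{\mu(\kappa)}{\kappa}\les\kappa^{-3/2}.
\end{equation}
Here $d\ell$ is arc length, and the level set is taken in the meridian quarter-disc.

Extend $\Omega$ evenly in $r$ to the half-disc. There $\{\Omega=k\}$ is a compact one dimensional manifold. Its only boundary points are $(\pm r_k,0)$, where $\lambda g(r_k/\rho)=k$. So it contains an arc which joins these two points. The arc is symmetric in $r$, and hence meets the axis at exactly one point $(0,z_k)$. Let $\Gamma$ be the half of this arc which runs from $(r_k,0)$ to $(0,z_k)$. Its rotation about the axis divides $B_1^+$ into an inner region, adjacent to the origin, and an outer region.

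Since $-\Delta_5\Omega+W\cdot\nabla\Omega\ge0$, the minimum principle gives $\Omega\ge k$ in the inner region. In particular $\Omega(0,z)\ge k$ for $z\le z_k$. The components of $\{\Omega>k\}$ in the outer region do not touch the plane, so \eqref{eq:flux} gives $\int_{z_k}^1(\Omega(0,z)-k)_+dz\les1+k^{1/2}$. By \eqref{eq:Hbdry}, these two facts imply
\begin{equation}\label{eq:end}
H(0,z_k)+2kz_k\les M(k).
\end{equation}

At $(r_k,0)$ we have $\partial_r\Omega<0$. Hence the unit tangent to $\Gamma$, oriented towards the axis, is $(\partial_z\Omega,-\partial_r\Omega)/|\nabla\Omega|$. By \eqref{eq:dH}, along $\Gamma$,
\[
\frac{d}{d\ell}\big(H+k(\psi+2z)\big)\ge r\big(|\nabla\Omega|-k\big)\ge-\frac{k^2r}{4|\nabla\Omega|}.
\]
Recall that $\psi\ge0$, with $\psi=0$ on the axis. We integrate from any point of $\Gamma$ to $(0,z_k)$, and use \eqref{eq:coarea} and \eqref{eq:end}. This gives $H\les M(\kappa)$ on $\Gamma$. By \eqref{eq:plane}, the same bound holds on the rest of the boundary of the outer region. By \eqref{eq:Hsub} it holds throughout that region, which contains $\{\Omega\le\kappa\}$.

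\emph{Step 4: conclusion.} Given $x$, let $\kappa=\max(\Omega(x),\kappa_0)$. If $\kappa<\lambda/2$ we use Step 3, and otherwise we use \eqref{eq:top}. In both cases $H(x)\les M(2\widehat\Omega(x)+2\kappa_0)\les M(\widehat\Omega(x))$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bernoulli}}
Put $\overline F(R)=IR^{\sigma-1}$, so that $F(R)\les\overline F(R)$ for $R\le1$. Let $0<\eta\le1/40$, and set
\[
m=2+(2+\eta)(1-\sigma),\qquad \tau=\frac{m}{m+1}\in\Big(\frac23,1\Big).
\]
For $2\rho\le z\le1$, Lemma~\ref{lem:dirichlet} gives $\int_z^{2z}\Omega(0,z')\,dz'\les z^{-2}\overline F(z)^{2+\eta}$. Summing dyadically in \eqref{eq:Hbdry}, we get $H(0,z)\les I^{2+\eta}z^{-m}$. Lemma~\ref{lem:amick} then yields
\[
H\les z_0\widehat\Omega+I^{2+\eta}z_0^{-m}\quad\text{for }2\rho\le z_0\le1,\qquad\text{and}\qquad H\les1+\widehat\Omega .
\]
The two terms in the first bound balance at $z_*=(I^{2+\eta}/\widehat\Omega)^{1/(m+1)}$. By Lemma~\ref{lem:source},
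\[
\widehat\Omega\le\lambda\les\rho^{-3}\overline F(\rho)\le I^{2+\eta}\rho^{-m-1},
\]
so $z_*\gtrsim\rho$. If $z_*\le1$ we take $z_0=\max(z_*,2\rho)$, and otherwise we use the second bound. In either case $H\les1+I^{(2+\eta)(1-\tau)}\widehat\Omega^\tau$ in $B_1^+$.

Fix a dyadic $R\le1$, and write $\overline F=\overline F(R)$ and $\widehat\Omega_R=R^3\widehat\Omega(R\,\cdot)$. Since $m(1-\tau)=\tau$, the last bound rescales to
\begin{equation}\label{eq:Hscaled}
R^2H(Rx)\les R^2+\overline F^{(2+\eta)(1-\tau)}\,\widehat\Omega_R(x)^\tau\qquad\text{for }x\in B_1^+ .
\end{equation}
Let $A=\{x\in\R^3_+:1/2<|x|<1,\ r\ge\delta|x|\}$. We claim that
\begin{equation}\label{eq:circ}
\int_A\widehat\Omega_R\,dx\le C_\delta\overline F^{9/10}.
\end{equation}

If $R<4\rho$, then $\widehat\Omega_R\le\lambda R^3\les\overline F$. Lemma~\ref{lem:mass} with $\vartheta=1/2$ bounds the integral by $C\overline F^{3/4}$.

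If $R\ge4\rho$, then $\Omega_R$ vanishes on the plane for $|x|>1/2$, and Lemma~\ref{lem:dirichlet} gives $\norm{\nabla\Omega_R}_{L^2(|x|>1/2)}\les\overline F^{2+\eta}$. For $0<h\le1$, we use the Poincar\'e inequality in the polar angle where $z<h$, and Lemma~\ref{lem:mass} with $\alpha=8/15$ where $z>h$. This gives
\[
\int_A\Omega_R\,dx\les h^{3/2}\overline F^{2+\eta}+C_\delta h^{-8/15}\overline F^{1/2}.
\]
The choice $h=\overline F^{-3/4}$ proves \eqref{eq:circ}.

Now let $\vartheta<2/3$, and interpolate $\int_A\widehat\Omega_R^\tau$ between \eqref{eq:circ} and the $L^\vartheta$ bound of Lemma~\ref{lem:mass}. From \eqref{eq:Hscaled} we obtain
\[
\int_AR^2H_+(Rx)\,dx\les R^2+C_\delta\overline F^{\,e},\qquad
e=(2+\eta)(1-\tau)+\frac\vartheta2\,\frac{1-\tau}{1-\vartheta}+\frac9{10}\,\frac{\tau-\vartheta}{1-\vartheta}.
\]
In the limit $\eta\to0$, $\vartheta\to2/3$ we have $\tau\to\frac{4-2\sigma}{5-2\sigma}$, and
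\[
e\longrightarrow1-\frac{3\tau-2}{10}=1-\frac{1-\sigma}{5(5-2\sigma)}<1 .
\]
So we may fix $\eta$ and $\vartheta$, depending only on $\sigma$, such that $e\le1-c$ with $c\in(0,1/2)$. The contribution of $\{R/2<|x|<R\}$ to $J_\delta$ is then at most a constant times
\[
R^{3-\sigma}+C_\delta R^{1-\sigma}\overline F(R)^{1-c}=R^{3-\sigma}+C_\delta I^{1-c}R^{c(1-\sigma)}.
\]
Summing over dyadic $R\le1$ completes the proof.\qed

\section{The virial estimates}\label{sec:virial}

In this section we prove Proposition~\ref{prop:virial}. We write $s=r/|x|$.

\subsection{The energy away from the axis}
Given $\delta$, choose $\delta'\in(0,\delta)$ and a smooth nondecreasing function $\chi$ with
\[
\chi=0\ \text{ on }[0,\delta'],\qquad\chi=1\ \text{ on }[\delta,1],\qquad s\chi'(s)\le\delta .
\]
We use \eqref{eq:test} with $V=rf\,e_r$, where $f=|x|^{-\sigma}\chi(s)\zeta(2|x|)$. The integral over the plane is nonnegative. We have $\div V=2f+r\partial_rf$ and $U\otimes U:\nabla V=(f+r\partial_rf)U_r^2+r\partial_zf\,U_rU_z$. Substituting $P=H-\frac12|U|^2+ax\cdot U$, we obtain
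\begin{equation}\label{eq:radial}
\int q_f\,dx\le\int H\,(2f+r\partial_rf)\,dx+C_\delta I^{1/2},
\end{equation}
where
\[
q_f=\big(f+\tfrac12r\partial_rf\big)U_z^2-\tfrac12r\partial_rf\,U_r^2-r\partial_zf\,U_rU_z .
\]
The region $1/2\le|x|\le1$ contributes $O(1)$ to both integrals in \eqref{eq:radial}.

For $f_0=|x|^{-\sigma}$, a direct computation gives
\[
q_{f_0}=|x|^{-\sigma}\Big[\Big(1-\frac\sigma2\Big)U_z^2+\frac\sigma2\Big(sU_r+\frac z{|x|}U_z\Big)^2\Big]\gtrsim s^2|x|^{-\sigma}|U|^2 .
\]
Moreover $0\le r\partial_r[\chi(s)]\le\delta$ and $|r\partial_z[\chi(s)]|\le\delta$. Hence in $B_{1/2}^+$,
\[
q_f\ge\chi\,q_{f_0}-C\delta|x|^{-\sigma}|U|^2,\qquad 0\le2f+r\partial_rf\le3|x|^{-\sigma}\mathbf 1_{\{s\ge\delta'\}}.
\]
Since $s^2\le\chi s^2+\delta^2$, and the region $|x|>1/2$ contributes $O(1)$ to $\Theta$, inequality \eqref{eq:radial} implies \eqref{eq:virial1}.

\subsection{A kinematic inequality}
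The next lemma does not use the equation. It says that when $\Omega\ge0$, the flow near the axis cannot be predominantly radial. Let
\[
w(r,z)=z^{1-\sigma}\zeta(r/z).
\]
This weight is nondecreasing in $z$, nonincreasing in $r$, equal to $z^{1-\sigma}$ for $r\le z$, and zero for $r\ge2z$.

\begin{lemma}\label{lem:kinematic}
We have $\displaystyle\int_{\{r<z\}}z^{-\sigma}\big(U_r^2-U_z^2\big)\,dx\les\Theta$.
\end{lemma}

\begin{proof}
By \eqref{eq:BS} we have $r|\nabla\Phi|\les|U|+\Phi$. Since $\Phi(r,0)=0$, also $\int_0^{2r}\Phi^2dz\les\int_0^{2r}U_r^2\,dz$. Therefore
\begin{equation}\label{eq:thick}
\int_{\{r>z/2\}}|X|^{-\sigma}\big(|\nabla\Phi|^2+|X|^{-2}\Phi^2\big)dX\les\Theta .
\end{equation}
Multiplying $-\Delta_5\Phi=\Omega$ by $w\,\partial_z\Phi$ gives the Rellich identity
\[
\int\Omega\,w\,\partial_z\Phi\,dX=\int\Big(\tfrac12\partial_zw\big((\partial_z\Phi)^2-(\partial_r\Phi)^2\big)+\partial_rw\,\partial_r\Phi\,\partial_z\Phi\Big)dX .
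\]
We have $r^3(\partial_z\Phi)^2=rU_r^2$ and $r^3(\partial_r\Phi)^2=rU_z^2-\partial_r(2r^2\Phi^2)$. We integrate the last term by parts, and bound all the terms supported in $\{z<r<2z\}$ by \eqref{eq:thick}. The right side then equals
\[
\frac{\pi(1-\sigma)}2\int_{\{r<z\}}z^{-\sigma}(U_r^2-U_z^2)\,dx+O(\Theta).
\]

It remains to bound the left side from above. By symmetrization it equals $\frac12\iint K\,\Omega\,\Omega'\,dX\,dX'$, where primes denote evaluation at $X'$, and $K=w\,\partial_zG+w'\,\partial_{z'}G$. From \eqref{eq:green},
\[
K=-3c_5\,(w-w')(z-z')\big(d^{-5}-d_+^{-5}\big)+6c_5\,(wz'+w'z)\,d_+^{-5}=:K_1+K_2 .
\]

\emph{The term $K_1$.} By symmetry assume $r\ge r'$. If $z\le z'$, then $w\le w'$ and $K_1\le0$. If $z>z'$, then $w'-w\le w(r',z)-w(r,z)$. The right side vanishes when $r\le z$. When $r>z$, it is at most $C|X|^{-\sigma}(r-r')$: for $r\le4z$ use $|\partial_rw|\les z^{-\sigma}$, and for $r>4z$ note that it vanishes unless $r'<r/2$. Furthermore $(r-r')|z-z'|\le d^2$ and $d^2(d^{-5}-d_+^{-5})\le\frac53(d^{-3}-d_+^{-3})$. Hence, for all $X$ and $X'$,
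\[
K_1\les\big(|X|^{-\sigma}\mathbf 1_{\{r>z\}}+|X'|^{-\sigma}\mathbf 1_{\{r'>z'\}}\big)\,G .
\]
Let $\chi_1$ be a $0$-homogeneous cutoff, equal to $1$ on $\{r>z\}$ and to $0$ on $\{r<z/2\}$. Since $\Omega\ge0$, \eqref{eq:thick} gives
\[
\iint K_1\,\Omega\,\Omega'\les\int\chi_1|X|^{-\sigma}\Phi\,\Omega\,dX=\int\nabla\Phi\cdot\nabla\big(\chi_1|X|^{-\sigma}\Phi\big)dX\les\Theta .
\]

\emph{The term $K_2$.} For dyadic $R>0$ let
\[
\mathcal C_R=\{R\le|X|<2R,\ r\le2z\},\qquad m_R=\int\frac{z'\,\Omega'}{(R+|X'|)^5}\,dX' .
\]
For $X\in\mathcal C_R$, the distance $d_+$ is comparable to $R+|X'|$. Also $\int_{\mathcal C_R}\Omega\,dX\les R^4m_R$. Therefore
\[
\iint K_2\,\Omega\,\Omega'\les\sum_RR^{5-\sigma}m_R^2 .
\]
On the other hand $G\ge6c_5\,zz'd_+^{-5}$, so $\Phi\gtrsim R\,m_R$ on $\mathcal C_R$. The set $\mathcal C_R\cap\{r>z\}$ has five dimensional measure comparable to $R^5$. Hence
\[
R^{5-\sigma}m_R^2\les\int_{\mathcal C_R\cap\{r>z\}}|X|^{-\sigma-2}\Phi^2\,dX,
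\]
and the sum is $O(\Theta)$ by \eqref{eq:thick}.
\end{proof}

\subsection{The energy near the axis}
We use \eqref{eq:test} with the divergence-free field
\[
V=r^{-1}(-\partial_z\phi\,e_r+\partial_r\phi\,e_z),\qquad\phi=r^2w\,\zeta(2|x|).
\]
It is supported in $\{r\le2z\}$, so there is no contribution from the plane, and $|\nabla V|\les|x|^{-\sigma}$. In $B_{1/2}^+\cap\{r<z\}$ we have
\[
U\otimes U:\nabla V=(1-\sigma)z^{-\sigma}\Big(2U_z^2-U_r^2+\sigma\frac rz\,U_rU_z\Big).
\]
The integral of the last term is $O((\Theta I)^{1/2})$. The region $z<r<2z$ contributes $O(\Theta)$, and the region $|x|>1/2$ contributes $O(1)$. Since $\Theta\le I$, we conclude that
\[
\int_{\{r<z\}}z^{-\sigma}\big(2U_z^2-U_r^2\big)dx\les(\Theta I)^{1/2}+I^{1/2}.
\]
Finally,
\[
|U|^2=2\big(2U_z^2-U_r^2\big)+3\big(U_r^2-U_z^2\big).
\]
By Lemma~\ref{lem:kinematic}, the part of $I$ coming from $\{r<z\}$ is thus $O((\Theta I)^{1/2}+I^{1/2})$. The part coming from $\{r>z\}$ is at most $2\Theta$. Hence $I\les(\Theta I)^{1/2}+I^{1/2}$, which is \eqref{eq:virial2}. This completes the proof of Proposition~\ref{prop:virial}, and with it the proof of Theorem~\ref{thm:main}.\qed

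\end{document}
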